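\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fk}{\mathfrak{k}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Manifolds with abelian fundamental group which cannot collapse with bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

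We shall construct, in every dimension $n\geq5$, closed parallelizable manifolds with free abelian fundamental group and positive minimal volume. Here the minimal volume $\MinVol(M)$, introduced by Gromov \cite{G}, is the infimum of the volumes of the metrics on $M$ with $|\sec|\leq1$. Our main result (Theorem \ref{main}) gives, for each $m\geq n$, such a manifold $M^{n}$ with
\[
\pi_{1}(M)\cong\Z^{2m}\qquad\text{and}\qquad\MinVol(M)\geq c(n)\,m>0.
\]
It carries no F-structure, even if the local torus actions are allowed to have fixed points. Both conclusions hold for every closed oriented $n$-manifold which maps to $M$ with nonzero degree. We deduce that $M\times\R$ has no complete metric with bounded curvature and finite volume.

The classical obstructions to collapse are of two kinds. Characteristic numbers bound the minimal volume from below by Chern-Weil theory. Simplicial volume and minimal volume entropy do so as well (see \cite{G} and \cite{BCG}), but they vanish unless the fundamental group has exponential growth. In dimension 4 there are further obstructions from Seiberg-Witten theory (see \cite{L} and \cite{K}). In the other direction, Cheeger and Gromov \cite{CG1} use F-structures to produce collapse, and Paternain and Petean \cite{PP} have shown that these structures are abundant; for instance, every closed simply connected 5-manifold has one. This leaves the question of whether, above dimension 4, a manifold with vanishing characteristic numbers and a fundamental group of subexponential growth must collapse. Our examples show that the answer is no even for abelian groups. To our knowledge they are the first closed manifolds of dimension at least 5 with abelian fundamental group and no F-structure, and the first odd-dimensional ones with abelian fundamental group and positive minimal volume. The simply connected case is not decided here.

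Simplicial volume and minimal volume entropy depend only on the image of $[M]$ in the homology of $\pi_{1}(M)$ (see \cite{G} and \cite{Br}). For our manifolds this image is also represented by a disjoint union of flat tori. The obstruction comes instead from the rational homotopy type. There is a complex structure $J$ on the \emph{rational} vector space $H^{1}(M;\Q)$ for which all products $t\cup Jt\cup s$, and certain Massey products built from them, vanish. Nevertheless some product of $n$ classes of degree one is nonzero.

We shall see that an F-structure makes this impossible. After averaging, a product of $n$ closed 1-forms is concentrated on the regions where the orbits are homologically nontrivial circles. The class of such a circle is rational, so it is not an eigenvector of $J$. This allows us to write the contribution of the region as a boundary term, located where the circle meets a larger torus. The Massey products force the boundary term to vanish.

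The proof uses the Cheeger-Gromov theorem on the thin part (see \cite{CG2} and \cite{CFG}), and the examples come from Sullivan's realization theorem \cite{S} and framed surgery \cite{KM}. That a nonzero product of $n$ classes of degree one restricts \emph{global} circle actions is classical (see \cite{Y} and \cite{BH}). The Massey products we use are the ones which occur in the deformation $d+\varepsilon t$ of the de Rham complex in Novikov theory (see \cite{F}). The reader may also compare our cohomology classes with those of Bogomolov \cite{Bo}, which are nonzero but vanish on every abelian subgroup of a finite group.

All manifolds are smooth and without boundary. We often denote a closed form and its class by the same letter.

\section{The cohomology classes with vanishing triple products}

\subsection{The definition of an admissible pair}

Let $M$ be a closed manifold.

\begin{definition}
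Let $t$ be a closed 1-form and $u$ a closed 2-form on $M$. We say that $(t,u)$ is \textbf{null} if there are 2-forms $\beta$ and $\gamma$ on $M$ such that
\[
d\beta=t\wedge u,\qquad d\gamma=t\wedge\beta.
\]
\end{definition}

Thus $t\cup u=0$, and the Massey product $\langle t,t,u\rangle$, formed with the zero primitive of $t\wedge t$, vanishes. The definition makes sense in any commutative differential graded algebra over $\Q$.

\begin{lemma}
\label{null}Whether $(t,u)$ is null depends only on the cohomology classes of $t$ and $u$. The property is preserved by morphisms of commutative differential graded algebras, and a pair is null if its image under a quasi-isomorphism is null.
\end{lemma}

\begin{proof}
If $u$ is replaced by $u+dv$, replace $\beta$ by $\beta-t\wedge v$ and keep $\gamma$. If $t$ is replaced by $t+dh$, replace $\beta$ by $\beta+hu$ and $\gamma$ by $\gamma+h\beta+\frac{1}{2}h^{2}u$. The statement about morphisms is clear. Let $\Phi$ be a quasi-isomorphism and let $\beta,\gamma$ be as in the definition for $(\Phi t,\Phi u)$. Then $t\wedge u=d\beta_{0}$ for some $\beta_{0}$. After adding a closed element to $\beta_{0}$ we may assume that $\Phi\beta_{0}-\beta$ is exact. The closed element $t\wedge\beta_{0}$ then has exact image, so it is exact.
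\end{proof}

\begin{definition}
An \textbf{admissible pair} $(E,J)$ on $M$ consists of a subspace $E\subset H^{1}(M;\Q)$ and a $\Q$-linear map $J:E\rightarrow E$ such that $J^{2}=-1$ and $(t,Jt\cup s)$ is null for all $s,t\in E$.
\end{definition}

We regard $E$ as a vector space over $\Q(i)$ by means of $J$. Every $\Q(i)$-subspace of $E$ again gives an admissible pair. A map of nonzero degree between closed oriented manifolds is injective on rational cohomology, so it pulls admissible pairs back to admissible pairs.

\subsection{Two facts from linear algebra}

Let $E$ be a finite dimensional $\Q(i)$-vector space, let $J$ be multiplication by $i$, and let $A=\Hom_{\Q}(E,\Q)$. We view elements of $E$ as linear forms on $A$, and write $V^{\perp}\subset E$ for the annihilator of $V\subset A$.

\begin{lemma}
\label{no eigenvector}(i) If $x\in A$ is nonzero, then $t\mapsto(Jt)(x)$ does not vanish identically on $x^{\perp}$.

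(ii) If $x,y\in A$ are linearly independent, then $(t\wedge Jt)(x,y)\neq0$ for some $t\in E$.
\end{lemma}

\begin{proof}
If (i) failed, $J$ would preserve $x^{\perp}$ and would act on $E/x^{\perp}\cong\Q$ with square $-1$. For (ii), choose $t\in x^{\perp}$ with $(Jt)(x)\neq0$ and $t(y)\neq0$. Then $(t\wedge Jt)(x,y)=-t(y)\,(Jt)(x)\neq0$.
\end{proof}

For an alternating $\Q(i)$-multilinear form $\zeta:E^{n}\rightarrow\Q(i)$, let $\kappa(\zeta)$ be the least codimension over $\Q(i)$ of a $\Q(i)$-subspace to which $\zeta$ restricts to zero.

\begin{lemma}
\label{generic form}For $n\geq3$ there is $a(n)>0$ such that for every $m\geq n$ there is an alternating $n$-form $\zeta$ on $\Q(i)^{m}$ with $\kappa(\zeta)\geq a(n)\,m$.
\end{lemma}

\begin{proof}
Let $k=\lceil m/2\rceil$. Consider the pairs $(L,\zeta)$ where $L\subset\mathbb{C}^{m}$ is a $k$-dimensional subspace and $\zeta$ is a complex $n$-form with $\zeta|_{L}=0$. They form a variety of dimension $k(m-k)+\binom{m}{n}-\binom{k}{n}$, which is less than $\binom{m}{n}$ for large $m$. The forms defined over $\Q(i)$ are Zariski dense, so one of them occurs in no such pair. It has $\kappa(\zeta)\geq m-k+1\geq m/2$. For the finitely many remaining $m\geq n$ take any $\zeta\neq0$, for which $\kappa(\zeta)\geq1$.
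\end{proof}

\section{Review of the Cheeger-Gromov theory}

The material in this section is essentially contained in \cite{CG1} and \cite{CG2}. We carry out the averaging because we need it for closed forms and with control of supports.

\subsection{F-structures and the thin part}

\begin{definition}
An \textbf{F-structure} on an $n$-manifold $U$ consists of a locally finite cover by connected, relatively compact open sets $O_{\alpha}$, called charts, together with

\begin{enumerate}
\item connected finite normal coverings $\widetilde{O}_{\alpha}\rightarrow O_{\alpha}$, and

\item effective smooth actions of tori of dimensions $r_{\alpha}\geq1$ on the $\widetilde{O}_{\alpha}$, normalized by the deck groups.
\end{enumerate}

\noindent The action fields descend to a locally constant sheaf $\ft_{\alpha}$ of commuting vector fields on $O_{\alpha}$, and the images of the orbits are called $\ft_{\alpha}$-orbits. We require that $O_{\alpha}\cap O_{\alpha^{\prime}}$ be a union of $\ft_{\alpha}$-orbits for all $\alpha,\alpha^{\prime}$, and that $\ft_{\alpha}\subset\ft_{\alpha^{\prime}}$ on this set whenever $r_{\alpha}\leq r_{\alpha^{\prime}}$.
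\end{definition}

In \cite{CG1} an F-structure is a sheaf of tori acting locally. One obtains the description above by choosing a regular atlas \cite[Lemma 1.2]{CG1} and dividing each torus by the kernel of its action. As in \cite{PP}, we allow fixed points. An effective torus action on a connected manifold is free on a dense open set. Hence $r_{\alpha}\leq n$, and linearly independent local sections of $\ft_{\alpha}$ are pointwise independent on a dense set.

The only result about curvature that we need, apart from volume comparison, is \cite[Theorem 0.1]{CG2}.

\begin{theorem}
[Cheeger-Gromov]\label{CG}There is $\varepsilon=\varepsilon(n)\in(0,1)$ such that every complete $n$-manifold with $|\sec|\leq1$ has an open subset $U$ which carries an F-structure and contains all points of injectivity radius less than $\varepsilon$.
\end{theorem}

\subsection{Averaging over the tori of one dimension}

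Fix an F-structure on an oriented $n$-manifold $U$. For $1\leq r\leq n$ let $U_{r}$ be the union of the charts with $r_{\alpha}=r$. Their sheaves agree on overlaps and define a locally constant sheaf $\ft_{r}$ on $U_{r}$. For $q<r$ we have $\ft_{q}\subset\ft_{r}$ on $U_{q}\cap U_{r}$.

We call a subset of $U_{r}$ \textbf{$r$-saturated} if it is a union of $\ft_{r}$-orbits. The intersection of $U_{r}$ with any union of charts is $r$-saturated, and the saturation of a compact subset of $U_{r}$ is compact. A form on an open subset of $U_{r}$ is \textbf{$r$-invariant} if its Lie derivative along every local section of $\ft_{r}$ is zero.

Averaging over the torus on $\widetilde{O}_{\alpha}$ commutes with the deck group, so it descends to $O_{\alpha}$. Two charts with the same $r_{\alpha}$ give the same average on their overlap, because their fields generate the same torus action on each component of a common finite cover. We get an operator $\Av_{r}$ on the forms of any $r$-saturated open set $W$. It has the following properties.

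(\textbf{A1}) $\Av_{r}$ commutes with $d$, its values are $r$-invariant, and it fixes $r$-invariant forms. If $\eta$ is $r$-invariant, then $\Av_{r}(\eta\wedge\tau)=\eta\wedge\Av_{r}\tau$.

(\textbf{A2}) $\Av_{r}$ preserves compactness of supports and the integrals of compactly supported $n$-forms. If $f\geq0$, then $\Av_{r}f\geq0$, and $\Av_{r}f>0$ wherever $f>0$.

(\textbf{A3}) If $t$ is a closed 1-form on $W$, there is a unique function $h$ on $W$ with $dh=\Av_{r}t-t$ and $\Av_{r}h=0$. Indeed, $h$ exists on the preimage of $W$ in each $\widetilde{O}_{\alpha}$, since a torus acts trivially on cohomology. It is unique because a locally constant function equals its average. So the local solutions descend and patch.

(\textbf{A4}) If $h$ is a function on $W$ and $dh$ is $r$-invariant, then $h$ is $r$-invariant. Indeed, $K\mapsto Kh$ is a locally constant section of the dual of $\ft_{r}$, and it vanishes at a maximum of $h$ on each orbit.

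Finally, let $\beta$ be an $r$-invariant 2-form and let $K_{1},K_{2},K_{3}$ be local sections of $\ft_{r}$. As these commute, Cartan's formula gives
\begin{equation}
d\left(\beta(K_{1},K_{2})\right)=d\beta(K_{1},K_{2},\cdot),\qquad d\beta(K_{1},K_{2},K_{3})=0.\label{cartan}
\end{equation}

\subsection{Construction of invariant functions and 1-forms}

\begin{lemma}
\label{functions}Let $Z\subset U$ be compact. There are nonnegative functions $\rho_{r}\in C_{c}^{\infty}(U_{r})$, $1\leq r\leq n$, such that

\begin{enumerate}
\item the sets $W_{r}=\{\rho_{r}>0\}$ cover $Z$,

\item $\rho_{r}$ is $r$-invariant on $U_{r}$, and

\item $\rho_{r}$ is $p$-invariant on $W_{p}$ for all $p$ and $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose nonnegative $f_{r}\in C_{c}^{\infty}(U_{r})$ whose sum is positive on $Z$. We define $\rho_{r}$ by downward induction on $r$. Once $\rho_{p}$ is defined, fix a $p$-invariant $\sigma_{p}\in C_{c}^{\infty}(U_{p})$ with values in $[0,1]$ which equals 1 on the support of $\rho_{p}$. It is obtained by averaging a cutoff function.

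To get $\rho_{r}$, start with $\Av_{r}f_{r}$ and apply, in the order $p=r+1,\ldots,n$, the operations
\[
f\mapsto(1-\sigma_{p})f+\sigma_{p}\Av_{p}f.
\]
Each of them keeps $f$ nonnegative, and positive where it was positive. It keeps the support compact in $U_{r}$, since $U_{r}\cap U_{p}$ is $p$-saturated. It makes $f$ $p$-invariant on $W_{p}$. For $q<p$ it preserves $q$-invariance on any open subset of $U_{q}$, because $\sigma_{p}$ and $\Av_{p}f$ are $q$-invariant on $U_{q}\cap U_{p}$. This proves 1, 2, and the case $p\geq r$ of 3. The case $p<r$ follows from 2.
\end{proof}

Given such functions, we call a form \textbf{invariant} if it is $r$-invariant on $W_{r}$ for every $r$. Note that $W_{r}$ is $r$-saturated.

\begin{lemma}
\label{forms}Let $E$ be a finite dimensional $\Q$-vector space of closed 1-forms with compact support in $U$. There are a relatively compact open set $O\subset U$, functions $\rho_{r}$ as in Lemma \ref{functions} for $Z=\overline{O}$, and a $\Q$-linear map $E\rightarrow C_{c}^{\infty}(U)$, $t\mapsto f_{t}$, such that each $t+df_{t}$ is invariant and vanishes outside $O$.
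\end{lemma}

\begin{proof}
Let $O$ be the union of the finitely many charts which meet the supports of the forms in a basis of $E$. Take $\rho_{p}$ and $\sigma_{p}$ from the previous proof. For $p=1,\ldots,n$ in turn, replace $t$ by $t+d(\sigma_{p}h)$, where $h$ is given by (A3) on $U_{p}$. This step is linear in $t$, and the new form equals $\Av_{p}t$ on $W_{p}$.

Suppose $t$ was $q$-invariant on $W_{q}$ for some $q<p$. Then $dh$ is $q$-invariant on the $q$-saturated set $W_{q}\cap U_{p}$, and so is $h$ by (A4). Hence the new form is still $q$-invariant on $W_{q}$. Lastly, $U_{p}\setminus O$ is $p$-saturated and $t$ vanishes there. Thus $dh=0$ on this set, and on each of its orbits $h$ equals its average, which is zero. So the new form vanishes outside $O$.
\end{proof}

\section{Classifying the pieces of an F-structure\label{sec pieces}}

In this section and the next, $M$ is a closed oriented manifold of dimension $n\geq5$ with an admissible pair $(E,J)$, and $U\subset M$ is an open set with an F-structure. We assume that every class in $E$ is represented by a form with compact support in $U$. By Lemma \ref{forms} we choose representatives, linearly in the class, which are invariant and vanish outside $O$. As before, $A=\Hom_{\Q}(E,\Q)$.

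\subsection{The pieces and their periods}

Choose $\delta>0$ so that the sets $\{\rho_{r}>\delta\}$ cover $\overline{O}$.

\begin{definition}
A \textbf{piece of rank} $r$ is a component $P$ of $W_{r}$ whose \textbf{core} $P^{\circ}=P\cap\{\rho_{r}>\delta\}$ is nonempty.
\end{definition}

There are finitely many pieces, since $\{\rho_{r}\geq\delta\}$ is compact. Pieces of the same rank are disjoint, and the cores cover $\overline{O}$. For every $p$ the set $P\cap W_{p}$ is $p$-saturated, because $\rho_{r}$ is constant on the $\ft_{p}$-orbits in $W_{p}$ and these orbits are connected.

If $\lambda:\R\rightarrow\R$ is smooth and vanishes near 0, then the function equal to $\lambda(\rho_{r})$ on $P$ and to 0 elsewhere is smooth and invariant, with compact support in $P$. We fix two such functions for each piece:
\[
\psi_{P}\text{ with }\psi_{P}=1\text{ on }P^{\circ},\qquad\chi_{P}\geq0\text{ with }\{\chi_{P}>0\}=P^{\circ}.
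\]

Let $K$ be a section of $\ft_{r}$ over a connected open subset of $P$. For $t\in E$ the function $t(K)$ is constant, since $t$ is closed and invariant. So $K$ determines an element $\overline{K}\in A\otimes\R$ by $\overline{K}(t)=t(K)$. The image of $K\mapsto\overline{K}$ is the same at all points of $P$. Each stalk of $\ft_{r}$ is spanned by fields whose flow has period one, and for these $t(K)$ is the integral of $t$ over a closed curve, which is rational. Therefore the image is $V_{P}\otimes\R$ for a rational subspace $V_{P}\subset A$.

We record three consequences of the definition.

(\textbf{P1}) If $P$ meets a piece $Q$ of higher rank, then $V_{P}\subset V_{Q}$.

(\textbf{P2}) If $V_{P}\neq0$, then some $t\in E$ is nowhere zero on $P$, and hence $P\subset O$.

(\textbf{P3}) Let $E_{P}\subset E$ be the subspace of classes which are exact on $P$. Then $E_{P}\subset V_{P}^{\perp}$.

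\subsection{Consequences of the cup product relation}

Given $s,t\in E$, Lemma \ref{null} provides 2-forms $\beta$ and $\gamma$ on $M$ with $d\beta=t\wedge Jt\wedge s$ and $d\gamma=t\wedge\beta$ for our representatives. On a piece $P$ of rank $r$ put $\beta_{P}=\Av_{r}\beta$ and $\gamma_{P}=\Av_{r}\gamma$. By (A1),
\begin{equation}
d\beta_{P}=t\wedge Jt\wedge s,\qquad d\gamma_{P}=t\wedge\beta_{P}\qquad\text{on }P.\label{averaged}
\end{equation}

\begin{lemma}
\label{periods}(i) Every piece has $\dim V_{P}\leq2$.

(ii) If $P$ has rank 2 and $\dim V_{P}=2$, then $E_{P}=V_{P}^{\perp}$.
\end{lemma}

\begin{proof}
(i) By (\ref{cartan}) and (\ref{averaged}), the trilinear form $t\wedge Jt\wedge s$ vanishes on $V_{P}$ for all $s,t\in E$. On a space of dimension at least 3, a 2-form whose product with every 1-form vanishes is zero. So if $\dim V_{P}\geq3$, then $t\wedge Jt$ vanishes on $V_{P}$ for all $t$. This contradicts Lemma \ref{no eigenvector}(ii).

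(ii) Here $K\mapsto\overline{K}$ is injective. Hence there are global sections $K_{1},K_{2}$ of $\ft_{2}$ on $P$ whose images form a basis of $V_{P}$. By Lemma \ref{no eigenvector}(ii) we can choose $t$ so that the constant $b=(t\wedge Jt)(K_{1},K_{2})$ is not zero. For $s\in V_{P}^{\perp}$, equations (\ref{cartan}) and (\ref{averaged}) give $d(\beta_{P}(K_{1},K_{2}))=bs$. Thus $s\in E_{P}$. The other inclusion is (P3).
\end{proof}

\subsection{A normal form on the pieces of rank two}

\begin{lemma}
\label{normal form}The representatives can be chosen so that, in addition, every $t\in E_{P}$ vanishes identically on $P^{\circ}$ whenever $P$ has rank 2 and $V_{P}\neq0$.
\end{lemma}

\begin{proof}
For each such $P$ choose a linear map $E\rightarrow C^{\infty}(P)$, $t\mapsto h_{P,t}$, which satisfies $dh_{P,t}=t$ for $t\in E_{P}$ and is zero on a complement of $E_{P}$. By (A4), applied on each $P\cap W_{p}$, the functions $\psi_{P}h_{P,t}$ are invariant. By (P2) they are supported in $O$. Replace $t$ by $t-\sum_{P}d(\psi_{P}h_{P,t})$. Since the pieces of rank 2 are disjoint, this has the required effect. It changes none of the spaces $V_{P}$ and $E_{P}$.
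\end{proof}

We use these representatives from now on. A piece of rank 1 with $V_{P}\neq0$ will be called an \textbf{essential circle piece}.

\begin{proposition}
\label{support}Let $t_{1},\ldots,t_{n}\in E$. Then $t_{1}\wedge\cdots\wedge t_{n}$ vanishes on the core of every piece which is not an essential circle piece.
\end{proposition}

\begin{proof}
Let $P$ be such a piece, of rank $r$. By Lemma \ref{periods}(i) there are two possibilities.

A. If $r>\dim V_{P}$, then near each point of $P$ there is a nonzero section $K$ with $\overline{K}=0$. Contraction with $K$ annihilates the $n$-form, and $K$ is nonzero on a dense set. So the form vanishes on $P$.

B. If $r=\dim V_{P}=2$, then by Lemmas \ref{periods}(ii) and \ref{normal form} the forms in $E$ span a space of dimension at most 2 at each point of $P^{\circ}$.
\end{proof}

\section{Vanishing of the products of top degree}

\subsection{Localization to the essential circle pieces}

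For an essential circle piece $P$ define an alternating $\Q$-multilinear form $\xi_{P}:E^{n}\rightarrow\R$ by
\[
\xi_{P}(t_{1},\ldots,t_{n})=\int_{M}\psi_{P}\,t_{1}\wedge\cdots\wedge t_{n}.
\]
A point where $t_{1}\wedge\cdots\wedge t_{n}\neq0$ lies in $O$, and hence in some core. By Proposition \ref{support} this is the core of an essential circle piece. These pieces are disjoint, so
\begin{equation}
\int_{M}t_{1}\wedge\cdots\wedge t_{n}=\sum_{P}\xi_{P}(t_{1},\ldots,t_{n}).\label{sum}
\end{equation}

We shall show that every term on the right is zero. Fix an essential circle piece $P$, write $V_{P}=\Q x$, and let $F=x^{\perp}$, a hyperplane in $E$. The forms in $F$ annihilate $\ft_{1}$ on $P$, so
\begin{equation}
\xi_{P}(t_{1},\ldots,t_{n})=0\qquad\text{if }t_{1},\ldots,t_{n}\in F.\label{on F}
\end{equation}
Call $t\in F$ \textbf{generic} if $(Jt)(x)\neq0$ and if $t\notin E_{Q}$ for every piece $Q$ with $F\not\subset E_{Q}$. By Lemma \ref{no eigenvector}(i) this excludes finitely many proper subspaces of $F$. Hence the generic elements span $F$.

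\subsection{The boundary term}

\begin{lemma}
\label{boundary}If $t\in F$ is generic and $s,t_{4},\ldots,t_{n}\in F$, then
\[
\xi_{P}(t,Jt,s,t_{4},\ldots,t_{n})=0.
\]
\end{lemma}

\begin{proof}
Choose $\beta$ and $\gamma$ for $s$ and $t$ as in \S\ref{sec pieces}, and put
\[
\varphi=t_{4}\wedge\cdots\wedge t_{n},\qquad\Theta=d\psi_{P}\wedge\varphi.
\]
The $(n-2)$-form $\Theta$ is invariant, has compact support in $P\subset O$, and vanishes on $P^{\circ}$. The invariant function $\chi=\sum_{Q}\chi_{Q}$, summed over all pieces, is positive on $\overline{O}$. So $\chi^{-1}\chi_{Q}\Theta$ is a smooth invariant form with compact support in $Q$. Stokes' theorem, followed by (A1) and (A2), gives
\begin{equation}
\xi_{P}(t,Jt,s,t_{4},\ldots,t_{n})=-\int_{M}\Theta\wedge\beta=-\sum_{Q}\int_{Q}\frac{\chi_{Q}}{\chi}\,\Theta\wedge\beta_{Q}.\label{stokes}
\end{equation}
Only pieces $Q$ of rank $r\geq2$ which meet $P$ can contribute. For such a piece we show that $\Theta\wedge\beta_{Q}=0$ on $Q^{\circ}$.

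By (P1) we have $x\in V_{Q}$. Let $\fk$ be the locally constant subsheaf of $\ft_{r}$ on $Q$ formed by the sections with $\overline{K}\in\R x$. Its rank is $k=r+1-\dim V_{Q}$, and $\dim V_{Q}\leq2$. Since $\psi_{P}$ is invariant and $t_{4},\ldots,t_{n}\in x^{\perp}$, contraction with any section of $\fk$ annihilates $\Theta$.

\textbf{Case 1}. ($k=1$) Then $r=\dim V_{Q}=2$. By Lemmas \ref{periods}(ii) and \ref{normal form}, the forms in the hyperplane $V_{Q}^{\perp}$ of $F$ vanish on $Q^{\circ}$. As $\varphi$ is a product of $n-3\geq2$ forms from $F$, it vanishes on $Q^{\circ}$.

\textbf{Case 2a}. ($k=2$, $F\subset E_{Q}$) By (P3) we have $V_{Q}=\Q x$, so $r=2$. By Lemma \ref{normal form} all forms in $F$ vanish on $Q^{\circ}$, and so does $\varphi$.

\textbf{Case 2b}. ($k=2$, $F\not\subset E_{Q}$) Since $t$ is generic, it is not exact on $Q$. For a local basis $K_{1},K_{2}$ of $\fk$ put
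\[
z=\beta_{Q}(K_{1},K_{2}),\qquad w=\gamma_{Q}(K_{1},K_{2}).
\]
The vectors $\overline{K}_{1}$ and $\overline{K}_{2}$ are linearly dependent, and $t(K_{1})=t(K_{2})=0$. Hence (\ref{cartan}) and (\ref{averaged}) give
\[
dz=(t\wedge Jt\wedge s)(K_{1},K_{2},\cdot)=0,\qquad dw=(t\wedge\beta_{Q})(K_{1},K_{2},\cdot)=zt.
\]
A change of basis multiplies $z$ and $w$ by the same nonzero constant. Suppose $z\neq0$ somewhere. Since $Q$ is connected, $z$ is then nowhere zero, and $w/z$ is a well defined function on $Q$ with $d(w/z)=t$. This is a contradiction, so $z=0$. The contraction of the $n$-form $\Theta\wedge\beta_{Q}$ with $K_{1}$ and $K_{2}$ is therefore $z\Theta=0$. These fields are pointwise independent on a dense set, so $\Theta\wedge\beta_{Q}=0$ on $Q$.

\textbf{Case 3}. ($k\geq3$) On a dense subset of $Q$ the $(n-2)$-form $\Theta$ is annihilated by three independent vectors. Hence $\Theta=0$ on $Q$.

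So every term in (\ref{stokes}) is zero.
\end{proof}

If $t$ is generic, then $E=F\oplus\Q\,Jt$. Lemma \ref{boundary} and (\ref{on F}) therefore show that $\xi_{P}(t,\cdot,\ldots,\cdot)$ vanishes on all of $E^{n-1}$. The generic elements span $F$, so the same holds for every $t\in F$. Thus $\xi_{P}$ descends to an alternating $n$-form on the line $E/F$, and it is zero. By (\ref{sum}) we obtain the following obstruction.

\begin{theorem}
\label{obstruction}Let $(E,J)$ be an admissible pair on a closed oriented manifold $M$ of dimension $n\geq5$. Suppose that an open set $U\subset M$ carries an F-structure and that every class in $E$ has a representative with compact support in $U$. Then
\[
t_{1}\cup\cdots\cup t_{n}=0\qquad\text{for all }t_{1},\ldots,t_{n}\in E.
\]
\end{theorem}

\begin{remark}
It is essential that $J$ has no rational eigenvalue. On $T^{n}\#T^{n}$ let $J$ act by $+1$ on the classes of one summand and by $-1$ on those of the other. The two kinds of classes have representatives with disjoint supports, so $t\wedge Jt=0$ and all the pairs $(t,Jt\cup s)$ are null. But this manifold has an F-structure \cite{PP} and a nonzero product of $n$ classes of degree one.
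\end{remark}

\section{Constructing the manifolds}

Fix $m\geq n\geq5$. Let $E=\Q(i)^{m}$, let $J$ be multiplication by $i$, and let $\zeta$ be the form given by Lemma \ref{generic form}.

\textbf{Step 1}: Write down a model. Let $\mathcal{M}$ be the free graded commutative $\Q$-algebra generated by $E$ in degree 1 and by $E\otimes\Sym^{2}E$ and $E\otimes\Sym^{3}E$ in degree 2. All tensor products here are over $\Q$. Define
\[
dt=0,\qquad d(s\otimes t^{2})=t\cdot Jt\cdot s,\qquad d(s\otimes t^{3})=t\cdot(s\otimes t^{2})\qquad(s,t\in E).
\]
The last two right-hand sides are linear in $s$ and homogeneous in $t$ of degrees 2 and 3, so these formulas define linear maps. We have $d^{2}=0$ because $t\cdot t=0$. Thus $\mathcal{M}$ is a minimal Sullivan algebra with finitely many generators, in which every pair $(t,Jt\cdot s)$ is null.

Such an algebra is the minimal model of a connected nilpotent rational space $X$ (see \cite{S} and \cite{BG}). That is, there is a quasi-isomorphism from $\mathcal{M}$ to the algebra $A_{PL}(X)$ of rational polynomial forms. Since $d=0$ in degree 1, we have $H^{1}(X;\Q)=E$ and $\pi_{1}(X)=\Hom_{\Q}(E,\Q)\cong\Q^{2m}$.

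\textbf{Step 2}: Find a homology class. Give the exterior algebra $\Lambda_{\Q(i)}E$ the zero differential. Let $\pi:\mathcal{M}\rightarrow\Lambda_{\Q(i)}E$ be the map of $\Q$-algebras which is the identity on $E$ and zero on the generators of degree 2. It commutes with the differentials, since $t\wedge it=0$ over $\Q(i)$. Hence $\operatorname{Re}\zeta\circ\pi$ is a linear functional on the finite dimensional space $H^{n}(\mathcal{M})=H^{n}(X;\Q)$. It defines a class $\mu\in H_{n}(X;\Q)$ with
\[
\left\langle t_{1}\cup\cdots\cup t_{n},\mu\right\rangle=\operatorname{Re}\zeta(t_{1},\ldots,t_{n})\qquad\text{for }t_{1},\ldots,t_{n}\in E.
\]

\textbf{Step 3}: Represent it by a manifold. By Serre's finiteness theorem \cite{Se}, framed bordism tensored with $\Q$ is rational homology. So there are a closed stably framed $n$-manifold $M$ and a map $f:M\rightarrow X$ with $f_{\ast}[M]=N\mu$ for some integer $N\neq0$. We may assume that $M$ is connected. After connected sums with copies of $S^{1}\times S^{n-1}$, mapped to $X$ through $S^{1}$, the image $L$ of $\pi_{1}(M)$ spans $\Q^{2m}$. Being finitely generated, $L$ is isomorphic to $\Z^{2m}$.

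The kernel of $\pi_{1}(M)\rightarrow L$ is normally generated by finitely many disjoint embedded circles, and these are null-homotopic in $X$. Framed surgery on them (see \cite[\S\S5 and 6]{KM}) does not change $f_{\ast}[M]$ and makes $\pi_{1}(M)\rightarrow L$ an isomorphism. Then $f^{\ast}$ identifies $E$ with $H^{1}(M;\Q)$. The map $f$ gives a morphism $\mathcal{M}\rightarrow A_{PL}(M)$, and $A_{PL}(M)\otimes\R$ is joined to the de Rham algebra by a chain of quasi-isomorphisms. By Lemma \ref{null}, $(E,J)$ is an admissible pair on $M$.

\textbf{Step 4}: Make it parallelizable. A closed connected stably parallelizable $n$-manifold is parallelizable if $n$ is even and its Euler characteristic is zero, or if $n$ is odd and $\sum_{j<n/2}\dim H_{j}(M;\Z/2)$ is even (see \cite{BK}). For even $n$ the Euler characteristic of $M$ is even. Connected sum with $S^{2}\times S^{n-2}$ raises it by 2, and connected sum with $S^{3}\times S^{n-3}$ lowers it by 2. For odd $n$, connected sum with $S^{2}\times S^{n-2}$ changes the parity of the sum above. These operations preserve $\pi_{1}(M)$, and the new manifold maps to the old one with degree one. So we may assume that $M$ is parallelizable.

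The outcome of the four steps is as follows.

\begin{proposition}
\label{examples}For $m\geq n\geq5$ there is a closed parallelizable $n$-manifold $M$ with $\pi_{1}(M)\cong\Z^{2m}$ and an admissible pair $(E,J)$ with $E=H^{1}(M;\Q)$, such that
\[
\left\langle t_{1}\cup\cdots\cup t_{n},[M]\right\rangle=N\operatorname{Re}\zeta(t_{1},\ldots,t_{n})
\]
for an integer $N\neq0$ and an alternating $\Q(i)$-multilinear form $\zeta$ with $\kappa(\zeta)\geq a(n)\,m$.
\end{proposition}

\section{Gromov's minimal volume in the abelian case}

It remains to see that few classes of degree one are lost on the thick part.

\begin{lemma}
\label{thick}There is $C=C(n)$ with the following property. Let $(M^{n},g)$ be closed with $|\sec|\leq1$, let $U$ be as in Theorem \ref{CG}, and let $E\subset H^{1}(M;\Q)$ be a subspace. Then the classes in $E$ which have a representative with compact support in $U$ form a subspace of codimension at most $C\vol(M,g)$.
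\end{lemma}

\begin{proof}
Let $p_{1},\ldots,p_{\nu}$ be a maximal $\varepsilon/10$-separated subset of $M\setminus U$. The injectivity radius at each $p_{j}$ is at least $\varepsilon$, so the disjoint balls $B(p_{j},\varepsilon/20)$ have volume at least $v(n)>0$. Hence $\nu\leq\vol(M,g)/v(n)$. The balls $B_{j}=B(p_{j},\varepsilon/5)$ cover $M\setminus U$, and by volume comparison each meets at most $C_{1}(n)$ of the others. Let $B$ be their union.

A closed 1-form $t$ has a unique primitive $h_{j}$ on $B(p_{j},\varepsilon)$ with $h_{j}(p_{j})=0$. If $B_{k}$ meets $B_{j}$, then $B_{k}\subset B(p_{j},\varepsilon)$ and $h_{j}-h_{k}$ is constant on $B_{k}$. There are at most $C_{1}\nu$ of these constants, and they depend linearly on $t$. If they all vanish, then $t$ is exact on $B$. So the restriction $H^{1}(M;\R)\rightarrow H^{1}(B;\R)$ has rank at most $C_{1}\nu$, and the same is true with rational coefficients. Finally, if $t=dh$ on $B$, choose $\sigma\in C_{c}^{\infty}(B)$ equal to 1 near $M\setminus U$. Then $t-d(\sigma h)$ has compact support in $U$.
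\end{proof}

\begin{theorem}
\label{main}For every $n\geq5$ there is $c(n)>0$ such that for every $m\geq n$ there is a closed parallelizable $n$-manifold $M$ with $\pi_{1}(M)\cong\Z^{2m}$ and the following property. If a closed oriented $n$-manifold $M^{\prime}$ admits a map of nonzero degree to $M$, in particular if $M^{\prime}=M$, then

(i) $M^{\prime}$ carries no F-structure, and

(ii) $\MinVol(M^{\prime})\geq c(n)\,m$.
\end{theorem}

\begin{proof}
Take $M$ from Proposition \ref{examples} and pull the admissible pair $(E,J)$ back to $M^{\prime}$. On $M^{\prime}$ the $n$-fold cup product on $E$ is still a nonzero multiple of $\operatorname{Re}\zeta$. If $\operatorname{Re}\zeta$ vanishes on a $\Q(i)$-subspace, then so does $\zeta$, as one sees by multiplying an argument by $i$. Since $\zeta\neq0$, Theorem \ref{obstruction} with $U=M^{\prime}$ gives (i).

Now let $g$ be a metric on $M^{\prime}$ with $|\sec|\leq1$. Let $E_{0}\subset E$ be the subspace from Lemma \ref{thick} and put $E^{\prime}=E_{0}\cap JE_{0}$. This is a $\Q(i)$-subspace whose codimension over $\Q(i)$ is at most $C\vol(M^{\prime},g)$. By Theorem \ref{obstruction}, applied to $(E^{\prime},J)$, the form $\zeta$ vanishes on $E^{\prime}$. Therefore
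\[
a(n)\,m\leq\kappa(\zeta)\leq C\vol(M^{\prime},g),
\]
and (ii) holds with $c(n)=a(n)/C$.
\end{proof}

\begin{corollary}
If $M$ is as in Theorem \ref{main}, then $M\times\R$ has no complete metric with bounded sectional curvature and finite volume.
\end{corollary}

\begin{proof}
Suppose there is one, scaled so that $|\sec|\leq1$. Since the volume is finite, the points of injectivity radius at least $\varepsilon(n+1)$ form a bounded set. So the set $U$ of Theorem \ref{CG} contains $M\times[b,\infty)$ for some $b$. Let $f$ be a smooth function equal to 0 on $M\times(-\infty,b]$ and to 1 on $M\times[b+1,\infty)$. We apply Lemma \ref{forms} to $df$. After adding a compactly supported function to $f$, we may assume that $df$ is invariant and vanishes outside $O$. By (A4), $f$ is invariant.

Let $\Sigma$ be the level set of a regular value of $f$ in $(0,1)$. It is a closed oriented hypersurface, contained in $O$, which separates the two ends. Hence some component $M^{\prime}$ of $\Sigma$ projects to $M$ with nonzero degree. Each $M^{\prime}\cap W_{r}$ is $r$-saturated. Cover $M^{\prime}$ by finitely many components of the sets $M^{\prime}\cap W_{r}\cap O_{\alpha}$ with $r_{\alpha}=r$, and restrict the coverings and the actions to them. The restricted actions have finite kernels, because the fixed set of a nontrivial circle action has codimension at least 2. Dividing by these kernels gives an F-structure on $M^{\prime}$, contrary to Theorem \ref{main}(i).
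\end{proof}

\end{document}
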